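\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{proposition}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}

\newcommand{\IA}{\mathbb{A}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\bl}{{\boldsymbol\lambda}}
\newcommand{\gd}{\mathfrak g^\vee_{\mathrm{aff}}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\sZ}{\mathsf Z}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Hom}{Hom}
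\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ic}{IC}

\title{Instantons on multi-Taub-NUT Orbifolds:\\ Colliding Centers and the Convolution Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how the intersection cohomology of a moduli space of framed $G$-bundles changes when the centers of a multi-Taub-NUT orbifold collide. For every simple, simply connected $G$, the direct image of the intersection complex decomposes exactly as a tensor product of integrable modules over the Langlands dual affine Lie algebra. This proves the convolution conjecture of Braverman and Finkelberg, which they established for $SL(N)$. We also show that the top-dimensional components of the convolution fibers form a basis of the highest weight vectors in the tensor product.
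\end{abstract}

\tableofcontents

\section{Introduction}

This paper proves the convolution conjecture of Braverman and Finkelberg for every simple, simply connected gauge group $G$. Cherkis, Larra\'in-Hubach and Stern \cite{CLS} found the asymptotic form of instantons on multi-Taub-NUT space. Among their reasons for studying these instantons are the predictions that the geometric Langlands correspondence for surfaces makes about the cohomology of the moduli spaces. The prediction specific to several centers is due to Witten \cite{Wi}. A center of multiplicity $k$ should carry an integrable level $k$ module over the Langlands dual $\gd$ of the affine Lie algebra of $G$, and a collision of centers should form the tensor product. Braverman and Finkelberg made this precise in \cite[Conjecture 3.7]{BF2}. They deduced the case $G=SL(N)$ from Nakajima's work on quiver varieties \cite{Na2} and level-rank duality, a route which is not available for general $G$.

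Fix positive integers $k_1,\dots,k_n$ with sum $k$. Let $\Gamma_k$ be the group of $k$-th roots of unity, acting on $\IA^2$ by $\zeta(x,y)=(\zeta x,\zeta^{-1}y)$. Consider the multi-Taub-NUT space with $n$ collinear centers of multiplicities $k_j$, in the complex structure singled out by their line. It is the toric orbifold $S$ with charts $[\IA^2/\Gamma_{k_j}]$ glued by
\[
z=x_jy_j,\qquad u=z^{k_1+\dots+k_{j-1}}x_j^{k_j}.
\]
The same orbifold underlies the ALE limit of the metric, and only its complex structure will be used. The center $p_j$ is the origin of the $j$-th chart. Let $C_j$ be the closure of $\{x_j=0\}$. The curves $C_1,\dots,C_{n-1}$ join consecutive centers. When the centers collide, these curves are contracted and $S$ is replaced by $S^\flat=[\IA^2/\Gamma_k]$. We compactify both orbifolds by the line at infinity $\ell$ of $[\IP^2/\Gamma_k]$, and write $\bar S$ for the compactification of $S$.

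A dominant level $k$ weight of $\gd$ is a triple $\lambda=(k,\bar\lambda,l)$, where the cocharacter $\bar\lambda$ of $G$ labels a conjugacy class of homomorphisms $\Gamma_k\to G$. Let $L(\lambda)$ be the corresponding integrable module, and set
\[
\ep(\lambda)=l+\frac{|\bar\lambda|^2}{2k}.
\]
Take dominant weights $\bl=(\lambda_1,\dots,\lambda_n)$ of levels $k_1,\dots,k_n$, with sum $\lambda$, and a dominant weight $\mu$ of level $k$. Let $\Bun^\bl_\mu$ be the moduli space of $G$-bundles on $\bar S$, framed along $\ell$, with holonomy $\bar\lambda_j$ at $p_j$, holonomy $\bar\mu$ at infinity, and
\[
c_2=\sum_j\ep(\lambda_j)-\ep(\mu).
\]
It is smooth of dimension $2\hgt(\lambda-\mu)$, where $\hgt$ denotes height. Let $\cU^\bl_\mu$ be its Uhlenbeck closure, recalled in Section~\ref{Sec:Quiver}. The corresponding spaces for $S^\flat$ are written $\Bun^\nu_\mu\subset\cU^\nu_\mu$. The collision induces a projective morphism $\varpi:\cU^\bl_\mu\to\cU^\lambda_\mu$, the \emph{convolution morphism}. Finally, put
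\[
M^\bl_\nu=\Hom_{\gd}\big(L(\nu),L(\lambda_1)\otimes\dots\otimes L(\lambda_n)\big).
\]

In Section~\ref{Sec:Fibers} we measure the part of a fiber of $\varpi$ that consists of bundles.

\begin{theoremA}
For every $E'\in\Bun^\nu_\mu$, the variety $\varpi^{-1}(E')\cap\Bun^\bl_\mu$ has dimension at most $\hgt(\lambda-\nu)$, and it has exactly $\dim M^\bl_\nu$ irreducible components of this dimension. It is empty unless $\nu\le\lambda$.
\end{theoremA}

To pass from bundles to intersection complexes one has to control the singularities of $\cU^\bl_\mu$. This is the main obstacle, since for general $G$ the space is defined only as a closure. A point $\omega\in\cU^\bl_\mu$ determines a framed bundle $E$ and finitely many ideal points, at which curvature has concentrated. Let $r$ be the number of distinct ideal points other than the centers. In Section~\ref{Sec:Local} we prove the following.

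\begin{theoremB}
The bundle $E$ is a $G$-bundle. If $d(\omega)=h^1(\ad E(-\ell))+2r$, then the analytic germ of $\cU^\bl_\mu$ at $\omega$ is the product of $(\IC^{d(\omega)},0)$ with another germ. If $\omega\notin\Bun^\bl_\mu$, then $d(\omega)<\dim\cU^\bl_\mu$.
\end{theoremB}

These two results give our main theorem, proved in Section~\ref{Sec:Conv}. Intersection complexes are normalized to be perverse, and that of the empty set is zero.

\begin{theoremC}
For every simple, simply connected $G$ and all $\bl$ and $\mu$,
\begin{equation}\label{main}
\varpi_*\ic(\cU^\bl_\mu)\ \cong\ \bigoplus_\nu M^\bl_\nu\otimes\ic(\cU^\nu_\mu).
\end{equation}
In particular, the image of $IH^*_c(\cU^\bl_\mu)\to IH^*(\cU^\bl_\mu)$ is the whole of the middle degree intersection cohomology, and it is isomorphic to $M^\bl_\mu$.
\end{theoremC}

Thus the direct image is perverse, no other supports or local systems occur, and the multiplicities do not depend on $\mu$.

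Section~\ref{Sec:Tensor} constructs the tensor product itself. We shall attach to every weight $\mu$, dominant or not, a variety $\cB^\bl_\mu$ of bundles on a partial compactification of $S$. The variety of Theorem~A is identified with a subset $\cC^\bl_\nu$ of $\cB^\bl_\nu$. Let $\cV^\bl_\mu$ be the vector space with basis the components of $\cB^\bl_\mu$ of dimension $\hgt(\lambda-\mu)$.

\begin{theoremD}
There is a weight preserving isomorphism
\[
\bigoplus_\mu\cV^\bl_\mu\ \cong\ L(\lambda_1)\otimes\dots\otimes L(\lambda_n)
\]
under which the Chevalley generators $e_i$ act by taking boundary divisors. The components of $\cC^\bl_\nu$ of dimension $\hgt(\lambda-\nu)$ form a basis of the highest weight vectors of weight $\nu$, that is, of $M^\bl_\nu$.
\end{theoremD}

Our proof of Theorem~A counts points over finite fields, and it owes much to earlier work. Kapranov \cite{Kap} related bundles on a blow-up to affine Hall polynomials. Braverman and Kazhdan \cite{BK} used surfaces like $S$ to define the spherical Hecke algebra of a loop group, and Braverman, Kazhdan and Patnaik \cite{BKP} computed its Satake transform by a Demazure--Lusztig recursion. We derive that recursion directly for bundles, because we have to keep track of $c_2$. In finite type, the relation between leading terms of Hecke structure constants and tensor product multiplicities is explained in \cite{Ha}. The divisor operators and the specialization map of Section~\ref{Sec:Tensor} follow the theory of Mirkovi\'c--Vilonen cycles in finite type \cite{MV,BKK,BGL}. In affine type $A$ a Lie algebra action on such cycles was constructed by Nakajima \cite{Na3}.

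Bouthier and Vasserot \cite{BV} recently obtained a Satake equivalence of abelian categories on an infinite-dimensional Grassmannian, and counted affine Mirkovi\'c--Vilonen cycles there. They do not use instanton moduli spaces, and they leave convolution aside.

\subsubsection*{A Perspective}
On a complete manifold, the image of compactly supported cohomology in cohomology is the topological lower bound for the space of $L^2$ harmonic forms. Theorem~C computes its intersection cohomology analogue for all gauge groups. Summed over the instanton number, the answer is a branching function of $\gd$, which is the kind of answer that $S$-duality leads one to expect \cite{VW}. We make no claim about $L^2$ harmonic forms themselves. Nor do we compare the associativity constraints on the two sides of \eqref{main}. The proof requires no formula for the stalks of $\ic(\cU^\nu_\mu)$, which are the subject of \cite{BF1}.

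\section{Geometric Preliminaries: Uhlenbeck Spaces}

\subsection{The Dual Affine Algebra}
Fix a maximal torus $T$ and a Borel subgroup $B=TN_+$ of $G$. Let $\Lambda$ be the cocharacter lattice, with the invariant form for which short coroots have square $2$. Let $\alpha_i$, $i\ne0$, be the simple roots, and let $\alpha_0$ be minus the highest root. The fundamental alcove is
\[
\Delta=\{\xi\in\Lambda\otimes\mathbb R:\ \alpha_i(\xi)+\delta_{i0}\ge0\text{ for all }i\}.
\]
Weights of $\gd$ are triples $\lambda=(k,\bar\lambda,l)$ with $\bar\lambda\in\Lambda$. We allow $l\in\IQ$, since changing $l$ only twists a module by a character. The simple roots $\beta_i$, the simple coroots $h_i$ and the height are given by
\[
\beta_i=(0,\alpha_i^\vee,\delta_{i0}),\qquad
\langle\lambda,h_i\rangle=\alpha_i(\bar\lambda)+k\delta_{i0},\qquad
\hgt(0,\gamma,l)=\rho(\gamma)+h^\vee l .
\]
Here $\rho$ is half the sum of the positive roots of $G$ and $h^\vee$ is the dual Coxeter number. A weight of level $k>0$ is dominant when $\bar\lambda/k\in\Delta$. Such $\bar\lambda$ classify homomorphisms $\Gamma_k\to G$ up to conjugacy \cite[\S3]{BF1}. Their centralizers are connected, because $G$ is simply connected.

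We write $w_i$ for the simple reflections of the affine Weyl group $W_{\rm aff}$, and $\chi_\lambda$ for the character of $L(\lambda)$. The function $2k\ep$ is the invariant quadratic form. Hence, by \cite[Prop.~11.4]{Kac},
\begin{equation}\label{norm}
\ep(\eta)\le\ep(\nu)\text{ for every weight $\eta$ of }L(\nu),\text{ with equality only if }\eta\in W_{\rm aff}\nu .
\end{equation}

\subsection{Bundles on Orbifold Surfaces}
Fix a faithful representation $G\subset SL(N)$ of Dynkin index $\iota$. We often regard a $G$-bundle $E$ as a vector bundle, whose second Chern number is then $\iota c_2(E)$. Three standard facts will be used.

\begin{enumerate}
\item[(S1)] A $G$-bundle on a smooth orbifold surface extends uniquely across finitely many points \cite[Thm.~6.13]{CTS}. In particular, a bundle $E$ on $S$ determines a bundle $E^\flat$ on $S^\flat$ that agrees with it off the contracted curves.
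\item[(S2)] Consider a family, over a smooth curve, of bundles defined off a section of a smooth family of projective orbifold surfaces. The number $c_2$ of the fiberwise extension can only drop at a special point. If it does not drop, the extensions form a family of bundles. Indeed, the reflexive extension to the total space has torsion free fibers, and the drop is a positive multiple of the colength of the special fiber in its double dual. The $G$-structure extends because $GL(N)/G$ is affine.
\item[(S3)] If two bundles are identified off a complete curve, the difference of their numbers $c_2$ depends only on the formal neighborhood of the curve. The same holds for $c_2(E)-c_2(E^\flat)$. This follows from the orbifold Riemann--Roch theorem.
\end{enumerate}

\begin{lemma}\label{dim}
$\Bun^\bl_\mu$ is smooth of pure dimension $2\hgt(\lambda-\mu)$.
\end{lemma}
\begin{proof}
The normal bundle of $\ell$ is positive and $E|_\ell$ is constant, so a section of $\ad E$ that vanishes on $\ell$ is zero. As $K_{\bar S}=-3\ell$, the groups $H^0$ and $H^2$ of $\ad E(-\ell)$ vanish. The space is therefore smooth of dimension $-\chi(\ad E(-\ell))$.

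Compare with the trivial bundle, for which this number is zero. Riemann--Roch gives the sum of $2h^\vee c_2(E)$, of the terms
\[
\frac1{k_j}\sum_{\alpha>0}\alpha(\bar\lambda_j)\big(k_j-\alpha(\bar\lambda_j)\big)
=2\rho(\bar\lambda_j)-\frac{h^\vee|\bar\lambda_j|^2}{k_j},
\]
and of a term at infinity that depends only on $\bar\mu$. The last term is the same for $S$ and $S^\flat$. The constant bundle with holonomy $\bar\mu$ on $S^\flat$ is rigid, so this term is $-2\rho(\bar\mu)+h^\vee|\bar\mu|^2/k$. Substituting the value of $c_2$ gives the claim.
\end{proof}

\subsection{Quiver Varieties}\label{Sec:Quiver}
We recall the description of framed vector bundles from \cite[\S2]{BF2}, which rests on \cite{Na1} and \cite[\S2]{Na2}. For $\Gamma_k$-modules $V$ and $W$, consider the scheme of $\Gamma_k$-equivariant solutions of the ADHM equation $[B_1,B_2]+IJ=0$. The group $G_V=\mathrm{Aut}_{\Gamma_k}(V)$ acts on it. Let $\mathfrak M$ be the quotient for the stability parameter attached to $S$, let $\mathfrak M^\flat$ be the affine quotient, and let $\varpi:\mathfrak M\to\mathfrak M^\flat$ be the natural projective morphism. Each solution defines a monad $\cE$ on $\bar S$. Its term in degree $m\in\{-1,0,1\}$ is a sum of bundles $\mathcal R_a(m\ell)$, where the $\mathcal R_a$ are the tautological line bundles.

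\begin{enumerate}
\item[(Q1)] Taking cohomology identifies the stable locus of $\mathfrak M$ with the moduli space of framed vector bundles of the topological type given by $(V,W)$. A solution whose orbit is closed in the semistable locus is the sum of a stable framed solution and of stable unframed ones. The monad of an unframed summand either is exact off the centers, or resolves the skyscraper sheaf of some other point, placed in degree one. A point of $\mathfrak M$ is determined up to finitely many choices by its bundle and its ideal points.
\item[(Q2)] The same holds for $\mathfrak M^\flat$ and $S^\flat$, and the two monads agree off the contracted curves. So if $\omega$ has bundle $E$, then $\varpi(\omega)$ has bundle $E^\flat$, and the ideal points off the contracted curves are unchanged.
\item[(Q3)] By the derived McKay correspondence, the groups $H^*(\mathcal Hom(\mathcal R_a,\mathcal R_b)(m\ell))$ and their products are the same on $\bar S$ as on $[\IP^2/\Gamma_k]$.
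\end{enumerate}

The representation of $G$ embeds $\Bun^\bl_\mu$ as a closed subvariety of the stable locus of one $\mathfrak M$. Following \cite[\S3]{BF2}, we let $\cU^\bl_\mu$ be its closure, with the reduced structure. Our arguments apply to any faithful representation. The spaces $\cU^\nu_\mu$ are placed in $\mathfrak M^\flat$ by adding a zero solution. That $\varpi$ maps $\cU^\bl_\mu$ into $\cU^\lambda_\mu$ will also follow from our dimension count.

\section{Modifications at a Single Center}\label{Sec:One}

In this section and the next, the ground field $F$ is either $\IC$ or a finite field of large characteristic that contains the roots of unity we need. Whenever we count, $F$ is finite, $q=|F|$ and $t=q^{-1}$.

\subsection{Modifications and Their Weights}
Attach to $S$ the affine plane with coordinates $z$ and $s=u/z^k$. Call the result $Y$, and let $D=\{s=0\}$ be the added divisor. The map $(z,u):Y\to\IA^2$ contracts the complete curves $C_1,\dots,C_n$ to the origin and is an isomorphism elsewhere. It is a composition of $n$ weighted blow-ups, each centered at the point $z=0$ of the proper transform of $\{u=0\}$.

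A \emph{modification} is a $G$-bundle $E$ on $Y$ with a trivialization off $\bigcup C_j$. We write $\mathbf 1$ for the trivial modification and put $c(E)=c_2(E)-c_2(\mathbf 1)$. By (S1) and formal gluing, a modification amounts to a point of the affine Grassmannian of $G$ over the function field of each $C_j$, with loop parameter $z$.

Using the trivialization, we write local frames of $E$ as $G$-valued functions. By the Iwasawa decomposition, $E$ has a formal frame at $D\cap C_n$ of the form
\[
g_0\in G\big(F[[s]]((z))\big),\qquad g_0|_{s=0}\in N_+\big(F((z))\big)\,z^{b},
\]
for a unique $b=b(E)\in\Lambda$. We call such a frame \emph{normalized}. Let $\cB^\bl$ be the set of modifications with holonomy $\bar\lambda_j$ at each $p_j$. Define
\begin{equation}\label{wt}
\wt(E)=\Big(k,\ -b(E),\ \sum_j\ep(\lambda_j)-c(E)\Big),
\end{equation}
and let $\cB^\bl_\mu$ consist of the modifications of weight $\mu$. Our aim is the leading term of
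\[
\Phi_\bl=\sum_{E\in\cB^\bl}t^{\hgt(\lambda-\wt E)}e^{\wt E}.
\]

For rational $\xi\in\Delta$, the element $s^\xi g_0s^{-\xi}$ is regular at $s=0$, because the Iwahori subgroup lies in the parahoric subgroup of $\xi$. Let $E^\xi$ be the bundle, on a root stack of $Y$ along $D$, that equals $E$ off $D$ and has the frame $s^{-\xi}$ along $D\setminus C_n$. Then $g_0s^{-\xi}$ is a frame of $E^\xi$ at $D\cap C_n$. Put $c_\xi(E)=c_2(E^\xi)-c_2(\mathbf 1^\xi)$.

\begin{lemma}\label{cxi}
$c_\xi(E)=c(E)+(b(E),\xi)$.
\end{lemma}
\begin{proof}
The number $-\iota c_\xi(E)$ is the degree of the relative determinant line of the vector bundles $E^\xi$ and $\mathbf 1^\xi$ along the exceptional curve. The lines for $\xi$ and for $0$ agree off $D$. Near $D$ they are the Pl\"ucker lines of the families of lattices $s^\xi g_0F[[z]]^N$ and $g_0F[[z]]^N$. At $s=0$ each lattice is obtained from $z^bF[[z]]^N$ by a loop in a unipotent subgroup normalized by $T$. So in both cases the Pl\"ucker coordinate indexed by $z^bF[[z]]^N$ is nonzero there. The element $s^\xi$ multiplies this coordinate by $s^{-\iota(b,\xi)}$. Hence the degrees differ by $-\iota(b,\xi)$.
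\end{proof}

For the rest of this section $n=1$, and we drop the index $j$. Thus $z=xy$, $u=x^k$ and $s=y^{-k}$. The ordinary blow-up $\pi:\tilde Y\to\IA^2_{z,x}$ of the origin covers $Y$ with degree $k$. Let $\tilde C$ be its exceptional curve and $\tilde E$ the pullback of $E$.

\begin{lemma}\label{bound}
We have $c(E)\ge0$. Both $h^1(\tilde E|_{\tilde C})$ and the order of the pole of the trivialization along $\tilde C$ are at most $k\iota c(E)$.
\end{lemma}
\begin{proof}
By Riemann--Roch, $a:=k\iota c(E)$ is the sum of the lengths of $R^1\pi_*\tilde E$ and $\mathcal O^N/\pi_*\tilde E$. The first sheaf surjects onto $H^1(\tilde E|_{\tilde C})$. The second is killed by the $a$-th power of the maximal ideal, so $\mathcal O^N(-a\tilde C)\subset\tilde E$. The same applies to the dual bundle.
\end{proof}

\subsection{The Splitting Type}
Let $E\in\cB^\lambda$. Besides $g_0$, choose two more formal frames. The first is $g\in G(F[s^{\pm1}]((z)))$, along $C\setminus\{0,\infty\}$. It exists because a generically trivial $G$-bundle on this curve reduces to $B$ and is therefore trivial. The second is a frame $g_\infty\in G(F[[y]]((x)))$ at the center with
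\[
g_\infty(\zeta x,\zeta^{-1}y)=g_\infty(x,y)\,\bar\lambda(\zeta)^{-1}.
\]
It exists over a finite field too, by Lang's theorem. Restricting the transition functions to $C$, we obtain
\[
\tau_0=(g^{-1}g_0)|_{z=0}\in G(F((s))),\qquad
\tau_\infty=(g^{-1}g_\infty)|_{x=0}\;y^{-\bar\lambda}\in G(F((s^{-1}))).
\]
Let $\mathcal I\subset G(F[[s]])$ be the Iwahori subgroup. Let $P\subset G(F((s^{-1})))$ be the parahoric subgroup of those $p$ for which $y^{-\bar\lambda}py^{\bar\lambda}$ is regular at $y=0$. The pair $(\tau_0\mathcal I,\tau_\infty P)$ is well defined up to the diagonal action of $G(F[s^{\pm1}])$.

By the Birkhoff decomposition, its orbit contains $(\mathcal I,wP)$ for some $w\in W_{\rm aff}$, unique modulo the stabilizer of $\lambda$. Here the map $\xi\mapsto\bar w\xi+\gamma$ is represented by $s^{-\gamma}\bar w$. We call $\eta=w\lambda$ the \emph{label} of $E$. It records the isomorphism class of $E|_C$ with its $B$-reduction at $s=0$.

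\begin{lemma}\label{label}
If $E$ has label $\eta$, then $\tilde E|_{\tilde C}$ has transition function $y^{\bar\eta}$. The only modification with label $\lambda$ is the point $z^{-\bar\lambda}$ of the affine Grassmannian, and its weight is $\lambda$.
\end{lemma}
\begin{proof}
The transition function is $\tau_0^{-1}\tau_\infty y^{\bar\lambda}$. Up to factors regular at the two ends it is $s^{-\gamma}\bar wy^{\bar\lambda}=y^{\bar\eta}\bar w$.

Suppose the label is $\lambda$, and choose $g$ so that $\tau_0\in\mathcal I$ and $\tau_\infty\in P$. Multiply the point of the Grassmannian by $x^{\bar\lambda}$. This gives a bundle on $\tilde Y$, trivialized off $\tilde C$, with the frames
\[
x^{\bar\lambda}g_0y^{\bar\lambda},\qquad x^{\bar\lambda}gy^{\bar\lambda},\qquad x^{\bar\lambda}g_\infty .
\]
The first equals $z^{\bar\lambda}s^\xi g_0s^{-\xi}$ with $\xi=\bar\lambda/k$, so it is indeed regular at $s=0$. On $\tilde C$ the transition functions are $y^{-\bar\lambda}\tau_0y^{\bar\lambda}$ and $y^{-\bar\lambda}\tau_\infty y^{\bar\lambda}$, and each is regular at its end. The bundle is therefore trivial on $\tilde C$, and so is pulled back from $\IA^2$. Its trivialization extends over the origin by Hartogs' theorem. Hence $E=z^{-\bar\lambda}$.

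Conversely, for $z^{-\bar\lambda}$ we may take $g=g_0=z^{-\bar\lambda}$ and $g_\infty=x^{-\bar\lambda}$. Then $\tau_0=\tau_\infty=1$, $b=-\bar\lambda$ and $c=|\bar\lambda|^2/2k$.
\end{proof}

\subsection{Reduction to a Tree}\label{Sec:Tree}
Fix $i$, and a rational point $\xi$ in the interior of the $i$-th wall of $\Delta$. Let $G_i\subset G$ be generated by $T$ and the root subgroups $\mathsf u_{\pm\alpha_i}$. The group $G_i(F((z)))$ acts on the tree of $SL(2,F((z)))$. Number the vertices of the standard apartment so that $z^\gamma$ takes the vertex $0$ to the vertex $\alpha_i(\gamma)$. Then $\mathsf u_{\alpha_i}(F((z)))$ fixes the end $-\infty$.

Let $K_i\cong SL(2,F[[z]])$ be generated by the elements $\mathsf u_{\pm\alpha_i}(u^{\pm\delta_{i0}}f)$ with $f\in F[[z]]$. It acts on the affine Grassmannian over $F(s)$, and so on modifications. For $\kappa\in K_i$ we may take $\kappa g$ and $\kappa g_\infty$ as frames of $\kappa E$. Thus $K_i$ preserves $\cB^\lambda$ and does not change $\tau_\infty$. Conjugation by $s^\xi$ identifies $K_i$ with the stabilizer, in $SL(2,F((z)))$, of the vertex $v_*$ numbered $k\delta_{i0}$.

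\begin{lemma}\label{tree}
One can attach to each $E\in\cB^\lambda$, in a $K_i$-equivariant way, a vertex $v(E)$ and a labeling of the edges at $v(E)$ by elements of $W_{\rm aff}\lambda$, with the following properties.
\begin{enumerate}
\item[(a)] The label of $E$ is that of the edge pointing to $-\infty$.
\item[(b)] Either all edges have the same label, and it is fixed by $w_i$, or there is an $\eta$ with $\langle\eta,h_i\rangle>0$ such that one \emph{special} edge has label $w_i\eta$ and all others have label $\eta$.
\item[(c)] Suppose the path from $v_*$ to $v(E)$ has length $a$, and that exactly $m$ of its steps lead away from $-\infty$. Then $\wt E=\nu-m\beta_i$, where $\nu$ depends only on the orbit $K_iE$ and $\langle\nu,h_i\rangle=a$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the frames $g'\in G(F((s))((z)))$ of $E$ for which $s^\xi g's^{-\xi}$ is regular at $s=0$. Its value $\bar g'$ at $s=0$ lies in $G_i(F((z)))$. Two such frames differ on the right by an element $f\in G(F((s))[[z]])$ with $\bar f\in G_i(F[[z]])$. The reduction $f|_{z=0}$ lies in the $i$-th minimal parahoric subgroup $P_i$. It lies in $\mathcal I$ exactly when $\bar f$ fixes the edge $[0,-1]$.

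So $v(E)=\bar g'\cdot0$ is well defined, and
\[
\bar g'\cdot[0,-1]\ \longmapsto\ (g^{-1}g')|_{z=0}\,\mathcal I
\]
is a bijection from the edges at $v(E)$ to $\tau_0P_i/\mathcal I$. Label each edge by the position of its image relative to $\tau_\infty P$. Replacing $g,g',g_\infty$ by $\kappa g,\kappa g',\kappa g_\infty$ shows equivariance. For $g'=g_0$ we have $\bar g'\in\mathsf u_{\alpha_i}(F((z)))z^b$, which gives (a).

For (b), let one of the edges correspond to the pair $(\mathcal I,wP)$. Applying $w_i$ if necessary, we may assume that $\eta=w\lambda$ has $\langle\eta,h_i\rangle\ge0$. The subgroup $\mathsf u_{-\alpha_i}(s^{-\delta_{i0}}F)$ then fixes $wP$. It is transitive on the complement of $w_i\mathcal I$ in $P_i/\mathcal I$. The remaining point $w_i\mathcal I$ has label $w_i\eta$.

For (c), note that $\kappa$ identifies the pair $(E^\xi,\mathbf 1^\xi)$ with the pair $((\kappa E)^\xi,(\kappa\mathbf 1)^\xi)$ on the formal neighborhood of $C$. By (S3),
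\[
c_\xi(\kappa E)=c_\xi(E)+c_\xi(\kappa\mathbf 1).
\]
So $\kappa\mapsto c_\xi(\kappa\mathbf 1)$ is a homomorphism to $\IQ$, and it vanishes because $K_i$ is perfect. This holds for all $\xi$ in the interior of the wall. By Lemma~\ref{cxi} and \eqref{wt}, the weights on an orbit differ by multiples of $\beta_i$. Finally, $v(E)$ lies on the horocycle through the vertex $\alpha_i(b)$. Hence $a-2m=k\delta_{i0}-\alpha_i(b)=\langle\wt E,h_i\rangle$.
\end{proof}

\begin{proposition}\label{satake}
Each coefficient of $\Phi_\lambda$ is a polynomial in $t$ that does not depend on $F$. Only weights of $L(\lambda)$ occur, and $\Phi_\lambda|_{t=0}=\chi_\lambda$.
\end{proposition}
\begin{proof}
Let $J_\eta$ be the contribution of the modifications with label $\eta$. By Lemma~\ref{label}, $J_\lambda=e^\lambda$. The Demazure--Lusztig operators
\[
T_i=t\,w_i+\frac{1-t}{e^{\beta_i}-1}\,(1-w_i)
\]
satisfy $T_i^2=(t-1)T_i+t$. We claim that
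\begin{equation}\label{rec}
J_{w_i\eta}=T_iJ_\eta\qquad\text{if }\langle\eta,h_i\rangle>0 .
\end{equation}

The modifications with label $\eta$ or $w_i\eta$ form a union of $K_i$-orbits. Each orbit is finite, since a deep congruence subgroup acts trivially on it. Consider one orbit, with $a$ and $\nu$ as in Lemma~\ref{tree}. If $a=0$ then $T_ie^\nu=te^\nu$. If $a>0$ then
\[
T_ie^\nu=(1-t)\sum_{0<m<a}e^{\nu-m\beta_i}+e^{\nu-a\beta_i}.
\]
The orbit maps onto the sphere of radius $a$ about $v_*$, with fibers of equal size. For $a>0$, this sphere has one vertex with $m=0$, has $(q-1)q^{m-1}$ vertices for each $0<m<a$, and has $q^a$ vertices with $m=a$.

If $m>0$, the edge pointing to $-\infty$ is the edge pointing to $v_*$. If $m=0$, it is one of the edges not pointing to $v_*$, and the stabilizer of the vertex in $K_i$ permutes these transitively. Up to a common positive factor, the orbit therefore contributes to $(J_\eta,J_{w_i\eta})$ the pair
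\[
\begin{array}{ll}
(e^\nu,\ te^\nu)&\text{if }a=0,\\
(e^\nu,\ T_ie^\nu)&\text{if the special edge points to }v_*,\\
((1-t)e^\nu+T_ie^\nu,\ te^\nu)&\text{otherwise.}
\end{array}
\]
In each case $T_i$ takes the first entry to the second. The first entry is never zero, so if finitely many modifications have label $\eta$, the same is true of $w_i\eta$. By induction all the $J_\eta$ are finite sums, and \eqref{rec} holds.

Thus $J_{w\lambda}=T_we^\lambda$, where $w$ is shortest in its coset and $T_w$ is the product along a reduced word. Each $T_i$ preserves the span of the weights of $L(\lambda)$. By Lemmas~\ref{bound} and~\ref{label}, the weight of $E$ bounds its label independently of $F$. So each coefficient of $\Phi_\lambda$ is a fixed finite sum of polynomials.

At $t=0$ the operator $1+T_i$ is the Demazure operator. The product of these along a reduced word for $w$ is $\sum_{w'\le w}T_{w'}$, and $T_{w'}e^\lambda=0$ unless $w'$ is shortest in its coset. By the Demazure character formula \cite[Ch.~VIII]{Ku}, this product takes $e^\lambda$ to the character of the Demazure module of $w$. These modules exhaust $L(\lambda)$.
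\end{proof}

\section{Fibers of the Convolution Morphism}\label{Sec:Fibers}

We return to $n$ centers and compute $\Phi_\bl$ in two ways. We first contract the last curve $C_n$, and then all of the others.

\begin{proposition}\label{product}
$\Phi_\bl=\Phi_{\lambda_1}\cdots\Phi_{\lambda_n}$.
\end{proposition}
\begin{proof}
Contract $C_n$ to a smooth point. By (S1), a modification $E$ induces a modification $E_1$ with $n-1$ centers. Choose a normalized frame $g_0$ for each such $E_1$. In this frame, $E$ becomes a modification $E_2\in\cB^{\lambda_n}$ on the last weighted blow-up, and $E\mapsto(E_1,E_2)$ is a bijection.

Pulling back $E_1$ does not change $c_2$, so $c(E)=c(E_1)+c(E_2)$ by (S3). The product of $g_0$ and a normalized frame of $E_2$ is a normalized frame of $E$, so $b(E)=b(E_1)+b(E_2)$. Hence weights add, and the result follows by induction.
\end{proof}

Iterating this bijection attaches to $E$ an element of each $\cB^{\lambda_j}$. We call these its \emph{factors}.

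Now contract $C_1,\dots,C_{n-1}$. This turns $E\in\cB^\bl$ into a modification $E^\flat$ with a single center of multiplicity $k$. Define a dominant weight $\nu=\nu(E)$ by requiring $E^\flat$ to have holonomy $\bar\nu$ and
\begin{equation}\label{nu}
c(E)-c(E^\flat)=\sum_j\ep(\lambda_j)-\ep(\nu).
\end{equation}
As an element of $\cB^\nu$, the modification $E^\flat$ has the same weight as $E$.

Let $\cC^\bl_\nu\subset\cB^\bl_\nu$ consist of the $E$ with $\nu(E)=\nu$ and $E^\flat=z^{-\bar\nu}$. All bundles with holonomy $\bar\nu$ are isomorphic on the formal neighborhood of the center. By formal gluing and (S3), such an isomorphism identifies $\cC^\bl_\nu$ with the set of $E$ with $\nu(E)=\nu$ over any other point of $\cB^\nu$. By (Q2), it also identifies $\cC^\bl_\nu$ with the variety in Theorem~A. The first identification gives
\begin{equation}\label{hecke}
\Phi_{\lambda_1}\cdots\Phi_{\lambda_n}=\sum_\nu t^{\hgt(\lambda-\nu)}\,|\cC^\bl_\nu(F)|\ \Phi_\nu .
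\end{equation}

\begin{proposition}\label{count}
Over $\IC$, the set $\cB^\bl_\mu$ is empty unless $\mu$ is a weight of $\bigotimes L(\lambda_j)$. Its dimension is at most $\hgt(\lambda-\mu)$, and the number of its components of this dimension is the multiplicity of that weight. The set $\cC^\bl_\nu$ has exactly $\dim M^\bl_\nu$ components of dimension $\hgt(\lambda-\nu)$.
\end{proposition}
\begin{proof}
The numbers $c$ of the factors are nonnegative, and their sum is determined by $\mu$. By Lemma~\ref{bound}, the poles of the modifications in $\cB^\bl_\mu$ are bounded independently of $F$. So $\cB^\bl_\mu$ and $\cC^\bl_\nu$ are the sets of points of constructible subsets of a Quot scheme \cite{OS}, of finite type over a localized ring of cyclotomic integers. Their dimensions and numbers of geometric components are the same over $\IC$ as in large characteristic.

Let $F$ run through the extensions of one finite field. By Proposition~\ref{satake}, the coefficients of $\Phi_\nu$ converge to those of $\chi_\nu$. All terms in \eqref{hecke} are nonnegative and $e^\nu$ occurs in $\Phi_\nu$, so only weights $\nu\le\lambda$ appear there. Compare coefficients of $e^\nu$ in \eqref{hecke} with those in $\prod\chi_{\lambda_j}=\sum\dim M^\bl_\nu\,\chi_\nu$. By induction on $\hgt(\lambda-\nu)$,
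\[
q^{-\hgt(\lambda-\nu)}|\cC^\bl_\nu(F)|\longrightarrow\dim M^\bl_\nu .
\]
By Proposition~\ref{product}, $q^{-\hgt(\lambda-\mu)}|\cB^\bl_\mu(F)|$ converges to the weight multiplicity, and it is zero if $\mu$ is not a weight. The Lang--Weil estimate now gives the assertions.
\end{proof}

This proves Theorem~A. From now on the ground field is $\IC$.

\section{Local Structure of Uhlenbeck Spaces}\label{Sec:Local}

We prove Theorem~B by constructing $d(\omega)$ vector fields on $\cU=\cU^\bl_\mu$ that are independent at $\omega$. The argument has three steps.
\begin{enumerate}
\item The $G$-structure extends over the boundary of $\cU$, away from the ideal points.
\item Regluing along an ample curve that misses the ideal points deforms all nearby monads at once. It respects the $G$-structure, and so defines a vector field on $\cU$.
\item At $\omega$, these deformations move the bundle and the ideal points in all directions.
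\end{enumerate}

Let $\mathsf m$ be a solution of the ADHM equation in the closed orbit over $\omega$. Take a small affine neighborhood of $\omega$ in $\mathfrak M$. Inside its affine preimage in the semistable locus, let $\sZ^\circ$ be the preimage of $\Bun^\bl_\mu$, and let $\sZ$ be the reduced closure of $\sZ^\circ$. Then $\mathsf m\in\sZ$, and $\sZ/\!/G_V$ is a neighborhood of $\omega$ in $\cU$. Let $\cE$ be the universal monad on $\sZ\times\bar S$. Let $\Omega$ be the open set on which it is fiberwise exact in degrees $\pm1$. On $\Omega$, which contains $\sZ\times\ell$, we regard $\cE$ as a vector bundle.

\subsection{Extension of the $G$-Structure}

\begin{lemma}\label{Gstr}
The $G$-structure of $\cE$ on $\sZ^\circ\times\bar S$ extends to $\Omega$.
\end{lemma}
\begin{proof}
Embed the affine variety $GL(N)/G$ as a closed orbit in a representation of $GL(N)$. Let $\mathcal T$ be the associated vector bundle on $\Omega$. The $G$-structure is a section $\sigma$ of $\mathcal T$ over $\sZ^\circ\times\bar S$. As the orbit is closed, it suffices to extend $\sigma$.

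On $\sZ\times\ell$ the framing extends it. An extension from one infinitesimal neighborhood of $\sZ\times\ell$ to the next is unique, because $\ell$ has positive normal bundle and $\mathcal T|_\ell$ is constant. The obstruction to it lies in $H^1(\sZ\times\ell,\mathcal T(-a\ell))$ for some $a>0$, which is a free $\mathcal O(\sZ)$-module. It vanishes on $\sZ^\circ$, so it vanishes. Thus $\sigma$ is regular on the formal neighborhood of $\sZ\times\ell$.

Choose a non-zero-divisor $f\in\mathcal O(\sZ)$ such that $f\sigma$ is regular on $\Omega$. The restriction of $f\sigma$ to the scheme $\Omega\cap\{f=0\}$ vanishes to all orders along $\sZ\times\ell$. Each associated point of this scheme is the generic point of a product $Z\times\bar S$, and such a product meets $\sZ\times\ell$. By Krull's intersection theorem the restriction is zero. Hence $\sigma$ is regular.
\end{proof}

In particular, the bundle $E$ of $\omega$ has a $G$-structure off finitely many points, and therefore everywhere.

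\subsection{Vector Fields}
Let $\cK=\mathcal Hom^\bullet(\cE,\cE)$. A solution of the linearized ADHM equation along $\sZ$ varies the differentials of $\cE$ by maps that vanish on $\ell$. It therefore defines a class in $\mathbb H^1(\sZ\times\bar S,\cK(-\ell))$. Infinitesimal gauge transformations do not change the framed complex, and define the zero class.

\begin{lemma}\label{KS}
Every $G_V$-invariant class in $\mathbb H^1(\sZ\times\bar S,\cK(-\ell))$ comes from a $G_V$-invariant solution of the linearized equation.
\end{lemma}
\begin{proof}
The term of $\cK(-\ell)$ in degree $m\in[-2,2]$ is a sum of bundles $\mathcal Hom(\mathcal R_a,\mathcal R_b)((m-1)\ell)$. By (Q3), its cohomology is governed by that of $\mathcal O_{\IP^2}(m-1)$. The only contribution in total degree one is therefore $H^0$ of the term with $m=1$.

So every class is a first order variation of the two differentials that vanishes on $\ell$ and preserves the vanishing of their composition. On $\IP^2$ this last condition is linear in the homogeneous coordinates. Its coefficients of $x$ and $y$ say that the variation is induced by a variation of $(B_1,B_2,I,J)$. The remaining coefficient is the linearized ADHM equation. Finally, average over the reductive group $G_V$.
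\end{proof}

\begin{proof}[Proof of Theorem B]
Let $o_1,\dots,o_r$ be the ideal points of $\omega$ other than the centers. Choose an effective Cartier divisor $H$, pulled back from an ample divisor on the coarse space of $\bar S$, that misses these points and the centers. Shrinking the neighborhood of $\omega$, we may assume $\sZ\times H\subset\Omega$. Replacing $H$ by a multiple, we may also assume that
\begin{equation}\label{serre}
H^1(\ad E(H-\ell))=0,\qquad H^1(T_{\bar S}(H-\ell))=0,
\end{equation}
and that sections of $T_{\bar S}(H-\ell)$ take arbitrary values at $o_1,\dots,o_r$. Since $H^2(\ad E(-\ell))=0$, it follows that $H^1(\ad E(H-\ell)|_H)=0$.

Let $\mathcal A$ be the Atiyah complex of $\cE$ relative to $\sZ$. It agrees with $\cK$ except in degree zero, where it consists of the termwise first order differential operators with a common scalar symbol. There is an exact sequence of complexes of vector bundles
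\[
0\to\cK\to\mathcal A\to T_{\bar S}\to0 .
\]
On $\Omega$ it is quasi-isomorphic to the usual Atiyah sequence.

Put $\cP=\mathcal A(H-\ell)/\cK(-\ell)$. This is an extension of $T_{\bar S}(H-\ell)$ by $\cK(H-\ell)|_H$, so its only cohomology sheaf is in degree zero. By Lemma~\ref{Gstr}, the operators that preserve the $G$-structure near $H$ define a subsheaf $\cP_G$ of this cohomology sheaf, with
\[
0\to\ad\cE(H-\ell)|_H\to\cP_G\to T_{\bar S}(H-\ell)\to0 .
\]
The connecting homomorphism of $\cP$ restricts to a map
\[
\partial:H^0(\cP_G)\to\mathbb H^1(\cK(-\ell)).
\]
All of these sheaves are flat over $\sZ$, so $\partial$ commutes with restriction to points of $\sZ$.

Let $\sigma$ be a $G_V$-invariant section of $\cP_G$. By Lemma~\ref{KS}, the class $\partial\sigma$ is represented by an invariant vector field along $\sZ$. At a point of $\sZ^\circ$ the monad is a $G$-bundle $E_1$, and $\cP_G$ is the quotient of its twisted $G$-Atiyah algebroid by $\ad E_1(-\ell)$. So there $\partial\sigma$ lies in $H^1(\ad E_1(-\ell))$, the tangent space of $\Bun^\bl_\mu$. The vector field is thus tangent to $\sZ^\circ$, and hence to its reduced closure $\sZ$. It descends to $\cU$ near $\omega$.

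We now find the values of these fields at $\mathsf m$. On $\{\mathsf m\}\times\bar S$ we have $H^1(\cP_G)=0$ by \eqref{serre}, and the stabilizer of $\mathsf m$ acts trivially on $\cP_G$. Any section there extends invariantly over the closed orbit of $\mathsf m$. By base change and averaging, it extends to an invariant section over $\sZ$.

The monad at $\mathsf m$ is a direct sum, and $\partial\sigma$ is block diagonal. Let $\vartheta\in H^0(T_{\bar S}(H-\ell))$ be the symbol of $\sigma$. Every $\vartheta$ occurs, because $H^1(\ad E(H-\ell)|_H)=0$.
\begin{itemize}
\item A summand that resolves $\mathcal O_{o_a}$ is exact near $H$. Its block is therefore its Atiyah class contracted with $\vartheta$. This is $\pm\vartheta(o_a)\in T_{o_a}S=\mathrm{Ext}^1(\mathcal O_{o_a},\mathcal O_{o_a})$, and these $r$ vectors are arbitrary.
\item If $\vartheta=0$, the block of $E$ is the image of $\sigma$ under $H^0(\ad E(H-\ell)|_H)\to H^1(\ad E(-\ell))$. This map is onto by \eqref{serre}.
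\end{itemize}
We obtain $d(\omega)$ invariant vector fields whose values at $\mathsf m$ are independent modulo the tangent space of the orbit. These values are fixed by the stabilizer of $\mathsf m$. They are therefore separated by invariant linear functions on a Luna slice, and they remain independent in the Zariski tangent space of $\cU$ at $\omega$.

By Rossi's theorem \cite{Ro}, a reduced analytic germ with $d$ vector fields that are independent at its base point is the product of $(\IC^d,0)$ and another germ. This gives the splitting.

Finally, invariant vector fields preserve the locus in $\sZ$ of points with stabilizer of positive dimension. The image of this locus is the boundary $\cU\setminus\Bun^\bl_\mu$. If $\omega$ lies in the boundary, the boundary thus has dimension at least $d(\omega)$, and $d(\omega)<\dim\cU$.
\end{proof}

\section{The Convolution Theorem}\label{Sec:Conv}

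\begin{proof}[Proof of Theorem C]
Write $\ic=\ic(\cU^\bl_\mu)$ and $\mathcal F=\varpi_*\ic$. The intersection complex of a germ of pure positive dimension has stalks in negative degrees. So by Theorem~B,
\begin{equation}\label{stalk}
\mathcal H^m(\ic)_\omega=0\quad\text{for}\quad
\begin{cases}m>-d(\omega),&\omega\in\Bun^\bl_\mu,\\ m\ge-d(\omega),&\omega\notin\Bun^\bl_\mu.\end{cases}
\end{equation}

\emph{Stalks of $\mathcal F$.} Let $\omega'$ be a point of the image of $\varpi$. It has a bundle $E'\in\Bun^\nu_\mu$, for some $\nu$, and $r'$ distinct ideal points off the center. Put $d'=d(\omega')=2\hgt(\nu-\mu)+2r'$.

Divide $\varpi^{-1}(\omega')$ into finitely many locally closed pieces. On each piece we require the bundle to lie in a fixed space $\Bun^{\boldsymbol\eta}_\mu$, and the number $r''$ of ideal points on the contracted curves, other than the centers, to be constant. Write $\eta=\sum\eta_j$. By (Q1), (Q2) and Theorem~A, the piece has dimension at most $\hgt(\eta-\nu)+r''$. On it, $d(\omega)=2\hgt(\eta-\mu)+2r'+2r''$. Therefore
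\[
2\dim(\text{piece})\le d(\omega)-d'.
\]
With \eqref{stalk}, this shows that $\mathcal F_{\omega'}$ lies in degrees $\le-d'$. It also shows that the closed subset $Z=\varpi^{-1}(\omega')\setminus\Bun^\bl_\mu$ contributes only in degrees $<-d'$.

If $r'>0$, then $Z$ is the whole fiber and $\mathcal H^{-d'}(\mathcal F)_{\omega'}=0$. If $r'=0$, put $h=\hgt(\lambda-\nu)$. There is an exact sequence of mixed Hodge structures \cite{Sa}
\[
\mathbb H^{-d'-1}(Z,\ic)\to H^{2h}_c\big(\varpi^{-1}(\omega')\cap\Bun^\bl_\mu\big)\to\mathcal H^{-d'}(\mathcal F)_{\omega'}\to0 .
\]
The complex $\ic$ is pure of weight $2h+d'$ and $Z$ is complete, so the first term has weights at most $2h-1$. The second term is top degree cohomology, and is pure of weight $2h$. The first map is thus zero and the second is an isomorphism.

\emph{Supports.} The set of points $\omega'$ with a given value of $d'$ has dimension at most $d'$. So $\mathcal F$ satisfies the support condition, and being self-dual it is perverse. By the decomposition theorem it is a sum of intersection complexes of local systems.

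A summand with support $Z'$ has nonzero cohomology in degree $-\dim Z'$ at a general point $\omega'\in Z'$. Hence $\dim Z'\ge d'\ge\dim Z'$, and then $r'=0$. So $Z'$ is the closure of a component of some $\Bun^\nu_\mu$. The sum of the local systems on $Z'$ is generically $\mathcal H^{-d'}(\mathcal F)$. We have seen that this is the permutation local system on the $h$-dimensional components of the varieties in Theorem~A.

\emph{Monodromy.} These varieties were identified with $\cC^\bl_\nu$ by choosing an equivariant formal frame of $E'$ at the center. The poles are bounded, so the identification depends only on a finite jet of the frame, and it does so algebraically. Such jets form a principal bundle over $\Bun^\nu_\mu$, on which our local system becomes generically trivial. The structure group is an extension of the centralizer of $\bar\nu(\Gamma_k)$ by a unipotent group, so it is connected. The local system is therefore trivial. By Theorem~A its rank is $\dim M^\bl_\nu$ on every component of $\Bun^\nu_\mu$. This proves \eqref{main}.

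The preimage of $\Bun^\nu_\mu$ in $\Bun^\bl_\mu$ has codimension at least $\hgt(\lambda-\nu)$. So a dense open set maps to $\Bun^\lambda_\mu$, and $\varpi$ does take values in $\cU^\lambda_\mu$.

\emph{Global cohomology.} Dilations of $\IA^2$ contract each $\cU^\nu_\mu$ to a point. The space $\cU^\mu_\mu$ is that point. Every other nonempty $\cU^\nu_\mu$ is a cone of pure positive dimension. For such a cone $\mathbb H^m(\ic)$ is the stalk at the vertex, so it vanishes for $m\ge0$. By duality $\mathbb H^m_c(\ic)=0$ for $m\le0$. The last assertion of the theorem now follows from \eqref{main}.
\end{proof}

By self-duality, the proof identifies the multiplicity space in \eqref{main} with the span of the components of $\cC^\bl_\nu$ of dimension $\hgt(\lambda-\nu)$. So far this space has been matched with $M^\bl_\nu$ only by its dimension. The last section supplies an isomorphism.

\section{The Tensor Product}\label{Sec:Tensor}

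Put $\cV^\bl=\bigoplus_\mu\cV^\bl_\mu$. By Proposition~\ref{count}, its character is $\prod\chi_{\lambda_j}$. In this section a \emph{component} of $\cB^\bl_\mu$ always means one of dimension $\hgt(\lambda-\mu)$.

\subsection{Boundary Operators}
We let the centers move apart. For $\tau\in\IC$, let $Y_\tau$ be obtained by making the $j$-th weighted blow-up at the point $z=j\tau$ of the proper transform $D$ of $\{u=0\}$. These orbifolds form a smooth family with $Y_0=Y$. Modifications, weights and factors are defined as before, with $s=u/\prod(z-j\tau)^{k_j}$ and with $b$ summed over the points $z=j\tau$. For $\tau\ne0$ a modification is simply the collection of its factors.

Fix $i$, and take $\xi$ and $G_i$ as in Section~\ref{Sec:Tree}. The restriction $E^\xi|_D$ is a generically trivialized $G_i$-bundle. By Lemma~\ref{cxi}, the class of $\wt E$ modulo $\IZ\beta_i$ is equivalent to the number $c_\xi(E)$ together with the degree of this $G_i$-bundle. Both are locally constant in families of bundles $E^\xi$.

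For a fixed class, let $X$ be the reduced moduli scheme of pairs $(\tau,E^\xi)$. Only finitely many weights in the class occur, so the poles are bounded and $X$ is locally closed in a Quot scheme of finite type. Let $X_\mu\subset X$ be the locus of weight $\mu$. The trivialization gives $E^\xi|_D$ a reduction to $T\mathsf u_{\alpha_i}$, whose degree is semicontinuous. Hence
\[
\overline{X_\mu}\subset\bigcup_{m\ge0}X_{\mu+m\beta_i}.
\]

The reduced scheme $X_\mu$ does not depend on $i$. Indeed, over a reduced base on which $b$ is constant, the Borel reductions along $D$ form a family. Locally on the base we can then choose frames compatible with them. The passage $g_0\leftrightarrow g_0s^{-\xi}$ converts families of bundles $E$ into families of bundles $E^\xi$, and conversely. We give $\cB^\bl_\mu$ the structure of the fiber of $X_\mu$ over $\tau=0$.

Extend $E^\xi|_D$ from $D=\IA^1$ to a bundle $\hat E$ on $\IP^1$, using the frame $z^{-\bar\mu}$ at infinity. Let $\Theta_\mu$ be the canonical section of $\det R\Gamma(\IP^1,\hat E(-1))^{-1}$ over $X$. It vanishes exactly where $\hat E$ is nontrivial. On $X_\mu$ the Borel reduction of $\hat E$ has degree zero, so $\hat E$ is trivial. On $X_{\mu+m\beta_i}$ with $m>0$ the reduction is destabilizing. So $\Theta_\mu$ cuts out the boundary of $X_\mu$ in its closure.

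For a component $Z$ of $\cB^\bl_\mu$, with closure $\bar Z$ in $X$, define
\[
e_i[Z]=\operatorname{div}(\Theta_\mu|_{\bar Z}).
\]
By the dimension bound of Proposition~\ref{count}, this cycle lies in $\cV^\bl_{\mu+\beta_i}$.

\begin{lemma}\label{cocyclic}
If $n=1$, the common kernel of the $e_i$ on $\cV^\lambda$ is the line $\cV^\lambda_\lambda$.
\end{lemma}
\begin{proof}
The map $E\mapsto E^\xi|_D$ is a $K_i$-equivariant morphism to the affine Grassmannian of $G_i$, and it induces $E\mapsto v(E)$. Over the sphere of radius $a$ it is a homogeneous bundle, and the stabilizer of a vertex is connected. In the notation of Lemma~\ref{tree}, the vertices with given $(a,m)$ form an irreducible variety of dimension $m$. Its closure contains the vertices with invariants $(a,m-1)$.

A component is thus described by its generic $(a,m)$ and by an irreducible component $R$ of the fiber over a vertex. Call it $Z(a,m,R)$. If $m=0$, it is closed in $X$ and is killed by $e_i$. If $m>0$, then $e_i[Z(a,m,R)]$ is a positive multiple of $[Z(a,m-1,R)]$ plus components with smaller $a$. So $\ker e_i$ is spanned by the components with $m=0$. The common kernel is spanned by the components that have $m=0$ for every $i$.

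Let $Z$ be such a component. The label is a constructible function, so it takes one value $\eta$ on a dense open subset of $Z$. Suppose $\eta\ne\lambda$, and choose $i$ with $\langle\eta,h_i\rangle<0$. For general $E\in Z$, the edge pointing to $-\infty$ is then the special edge. The stabilizer of $v(E)$ in $K_i$ preserves $Z$. As $m=0$, a general element $\kappa$ of this stabilizer moves that edge. Then $\kappa E$ has label $w_i\eta$, a contradiction. So $\eta=\lambda$, and $Z$ is the point $z^{-\bar\lambda}$.
\end{proof}

\begin{lemma}\label{highest}
For each number $\epsilon$, the components on which $\ep(\nu(E))\le\epsilon$ span a subspace of $\cV^\bl$ preserved by the $e_i$. The components of $\cC^\bl_\nu$ are killed by all $e_i$.
\end{lemma}
\begin{proof}
The number $c_\xi(E)$ is constant on $X$. By (S2), $c_\xi(E^\flat)$ can only drop under specialization. By \eqref{nu} and Lemma~\ref{cxi}, the same is true of $\ep(\nu(E))$. This gives the first claim.

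A boundary point $E$ of a component of $\cC^\bl_\nu$ would have weight $\nu+m\beta_i$ with $m>0$. This is also the weight of $E^\flat$, so it is a weight of $L(\nu(E))$. By \eqref{norm}, $\ep(\nu+m\beta_i)\le\ep(\nu(E))\le\ep(\nu)$. That is impossible for dominant $\nu$.
\end{proof}

\subsection{Specialization}

\begin{proposition}\label{fusion}
Specialization of cycles as $\tau\to0$ is an isomorphism
\[
\mathrm{sp}:\cV^{\lambda_1}\otimes\dots\otimes\cV^{\lambda_n}\to\cV^\bl .
\]
It commutes with the $e_i$, which act on the left side by the Leibniz rule.
\end{proposition}
\begin{proof}
Let $Z_j$ be a component of $\cB^{\lambda_j}_{\mu_j}$, and put $\mu=\sum\mu_j$ and $h=\hgt(\lambda-\mu)$. Let $Z_\tau$ be the set of modifications of $Y_\tau$ whose factors lie in the $Z_j$. It does not depend on the normalized frames used, since these form a torsor under a connected group.

The union of the $Z_\tau$ is swept out by an iterated fiber bundle over the $\tau$-line with fibers $Z_j$, so it is irreducible. By Proposition~\ref{count}, the closures of the sets $Z_0$ are exactly the components of $\cB^\bl_\mu$. Let $\mathcal Z$ be the closure of $\bigcup Z_\tau$ in $X_\mu$. By definition,
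\[
\mathrm{sp}([Z_1]\otimes\dots\otimes[Z_n])=\operatorname{div}(\tau|_{\mathcal Z}).
\]
This cycle contains the closure of $Z_0$ with positive coefficient.

Approach any point of $\mathcal Z\cap\{\tau=0\}$ along a curve in $\bigcup_{\tau\ne0}Z_\tau$. Let $c^{(j)}$ and $b^{(j)}$ be the invariants of the modification induced after the first $j$ blow-ups. By (S2), each $c^{(j)}$ can only drop in the limit. If none drops, the induced modifications form families, and each $\rho(b^{(j)})$ can only drop. If these do not drop either, then normalized frames can be chosen along the curve. The factors then vary in families, and the limit lies in $Z_0$. So $\mathrm{sp}$ is triangular, with positive diagonal, for the lexicographic order on $(\sum c^{(j)},\sum\rho(b^{(j)}))$. It is therefore an isomorphism.

For $\tau\ne0$, the determinant line is the tensor product of the determinant lines of the factors. The sections $\Theta_\mu$ and $\prod\Theta_{\mu_j}$ are pulled back from a product of affine Grassmannians of $G_i$. Both are nowhere zero on the product of the orbits $\mathsf u_{\alpha_i}(\IC((z)))z^{-\bar\mu_j}$, which is an increasing union of affine spaces. So they are proportional on its closure. This is the Leibniz rule.

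Finally, let $\bar{\mathcal Z}$ be the closure of $\mathcal Z$ in $X$, of dimension $h+1$. By the dimension bound, the common zero set of $\tau$ and $\Theta_\mu$ on $\bar{\mathcal Z}$ has dimension at most $h-1$. Intersecting with these two Cartier divisors in either order therefore gives the same cycle \cite[Thm.~2.4]{Fu}. This says that $e_i\circ\mathrm{sp}=\mathrm{sp}\circ e_i$.
\end{proof}

\subsection{The Serre Relations}

\begin{proof}[Proof of Theorem D]
Let $A$ be the free associative algebra on the $e_i$, with the coproduct for which they are primitive. Let $\mathfrak n$ be the positive part of $\gd$. Fix $i\ne i'$, and let $\psi\in A$ be the Serre element of degree
\[
\gamma=(1-\langle\beta_{i'},h_i\rangle)\beta_i+\beta_{i'}.
\]
It spans the primitive elements of this degree. We first show that $\psi$ acts by zero on every single center space $\cV^\lambda$.

Let $\nu$ be a dominant weight with all $\langle\nu,h_a\rangle$ large, and let $v_\nu$ be the basis vector of $\cV^\nu_\nu$. By Lemma~\ref{cocyclic}, the pairing
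\[
A_{\gamma'}\times\cV^\nu_{\nu-\gamma'}\to\IC v_\nu
\]
has no kernel in the second variable. For $\gamma'<\gamma$ both spaces have dimension $\dim U(\mathfrak n)_{\gamma'}$, so the pairing is perfect.

Consider the corresponding pairing of $A_\gamma$ with the weight $2\nu-\gamma$ subspace of $\cV^\nu\otimes\cV^\nu=\cV^{(\nu,\nu)}$. By Lemma~\ref{highest} and \eqref{norm}, it vanishes on the components with generic $\nu(E)\ne2\nu$. The number of other components is
\[
\dim L(2\nu)_{2\nu-\gamma}\le\dim U(\mathfrak n)_\gamma<\dim A_\gamma .
\]
So some nonzero element of $A_\gamma$ pairs to zero. By perfectness in lower degrees it is primitive, and hence a multiple of $\psi$. In particular, $\psi$ kills $\cV^\nu_{\nu-\gamma}$.

Now fix a dominant weight $\lambda$ and a weight $\eta$ of $L(\lambda)$. For $\nu$ sufficiently dominant, $L(\nu+\eta)$ has multiplicity $\dim L(\lambda)_\eta$ in $L(\lambda)\otimes L(\nu)$. By Lemma~\ref{highest} and Proposition~\ref{fusion}, the space $\cV^\lambda\otimes\cV^\nu$ contains that many independent vectors of weight $\nu+\eta$ killed by all $e_i$.

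In such a vector, the terms whose second factor has maximal height are killed by every $1\otimes e_i$. By Lemma~\ref{cocyclic} they lie in $\cV^\lambda_\eta\otimes v_\nu$. So these vectors project injectively to $\cV^\lambda_\eta\otimes v_\nu$, and by dimension they project onto it. Every $w\in\cV^\lambda_\eta$ thus extends to a vector $w\otimes v_\nu+\cdots$ killed by all $e_i$. Apply the primitive element $\psi$ and take the coefficient of $v_\nu$. Since $\psi$ kills $\cV^\nu_{\nu-\gamma}$, we get $\psi w=0$.

By the Gabber--Kac theorem \cite[Thm.~9.11]{Kac}, $\cV^\lambda$ is therefore an $\mathfrak n$-module. By Lemma~\ref{cocyclic}, its graded dual is generated by one vector. That vector is killed by $e_i^{\langle\lambda,h_i\rangle+1}$, for reasons of weight. These relations define the graded dual of $L(\lambda)$ as an $\mathfrak n$-module \cite[Cor.~10.4]{Kac}. The characters agree, so there is a unique graded $\mathfrak n$-isomorphism $\cV^\lambda\cong L(\lambda)$ that takes the point $z^{-\bar\lambda}$ to a chosen highest weight vector.

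Proposition~\ref{fusion} now gives $\cV^\bl\cong\bigotimes L(\lambda_j)$. The components of $\cC^\bl_\nu$ are independent highest weight vectors by Lemma~\ref{highest}. By Theorem~A there are $\dim M^\bl_\nu$ of them, so they form a basis.
\end{proof}

We close with an example. Take $k_1=k_2=1$, so that $S=T^*\IP^1$, and let $\lambda_1=\lambda_2=(1,0,0)$ and $\mu=(2,0,-m)$. Then $\Bun^\bl_\mu$ consists of the bundles with $c_2=m$ and trivial holonomy at infinity. For both $G=SL(2)$ and $G=E_8$, the multiplicity spaces form the vacuum Virasoro module of central charge $\frac12$ \cite{GKO}. Theorem~C gives
\[
\sum_{m\ge0}\dim IH^{2h^\vee m}(\cU^\bl_\mu)\,\mathsf q^m=1+\mathsf q^2+\mathsf q^3+2\mathsf q^4+2\mathsf q^5+3\mathsf q^6+\cdots .
\]
So the middle intersection cohomology of the spaces of $E_8$ instantons on the Eguchi--Hanson space is counted by the vacuum character of the Ising model.

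\end{document}
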